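\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\G}{\ensuremath{\mathrm{G}_2}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\hk}{\mathbin{\lrcorner}}
\newcommand{\dt}{\partial_t}
\newcommand{\To}{T^{\circ}}
\numberwithin{equation}{section}

\begin{document}

\title{A Flow of \G-Structures without Finite-Time Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
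\maketitle

\begin{abstract}
We construct a local, diffeomorphism invariant, second order parabolic flow of \G-structures that exists for all time, for every initial \G-structure on every compact $7$-manifold. Its torsion and curvature obey a bound independent of the manifold and of the initial data. The flow preserves conformally closed structures, and it increases Hitchin's functional of the underlying closed form within its cohomology class. For closed initial data it is Bryant's Laplacian flow until the curvature reaches a fixed threshold.

We then show that every solution converges smoothly to a torsion-free \G-structure, unless its volume tends to infinity or it collapses everywhere with bounded curvature. In particular, a diameter bound along one sequence of times implies convergence.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Flows of \G-structures are studied in order to find torsion-free \G-structures. Such a flow would ideally start from arbitrary data, exist for all time, and converge whenever some simple geometric quantity stays bounded. This paper gives a flow with these properties.

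In~\cite{K}, Karigiannis computed the evolution of the torsion under an arbitrary flow, hoping that the formulas would single out a well-behaved one. The second order quasilinear flows were later classified in~\cite{DGK}. The lectures~\cite{KB} ask how to choose a flow so that its fixed points are torsion-free and the maximum principle applies, and when one has long-time existence.

For the Laplacian flow~\cite{Br, BX}, the Dirichlet energy flow~\cite{WW} and the Ricci-harmonic flow~\cite{D}, the general theory consists of short-time existence, extension under assumed bounds~\cite{LW1, C, LLZ}, and stability of torsion-free structures~\cite{WW, LW2}. Long-time existence for large data has been proved under symmetry or K\"ahler reductions~\cite{HWY, LL, PS, FHY}. As far as we know, no parabolic flow whose fixed points are torsion-free was known to exist for all time from arbitrary data.

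Our flow is given in Definition~\ref{flowdefn}. It couples the Ricci flow to the isometric flow, adds explicit terms quadratic in the torsion, and expands the structure conformally wherever the curvature or torsion is large. The main results are as follows.
\begin{itemize}
\item Theorem~\ref{longtimethm}: on a compact manifold the flow exists for all $t \geq 0$, and
\[ |T|^2 + |\nabla T| + |\Rm| \leq C(1 + 1/t) \]
for an absolute constant $C$. Theorem~\ref{localthm} gives a bound at a point in terms of the initial data near that point alone.
\item Theorem~\ref{closedthm}: conformally closed structures $e^{3u}\ph_c$ stay conformally closed. The closed form $\ph_c$ moves by a weighted Laplacian flow in a fixed cohomology class.
\item Theorem~\ref{convergencethm}: either the flow converges smoothly to a torsion-free \G-structure, or the diameter tends to infinity.
\end{itemize}

The idea of enlarging a conformal factor where energy concentrates is due to Park~\cite{P1, P2}, for harmonic maps. Here the conformal factor is part of the unknown, and it feeds back into the curvature that it is meant to control. For Riemannian metrics this defeats the method (Remark~\ref{riemannianrmk}). For \G-structures it succeeds because of a fact stressed in~\cite[Section 2.3]{K}. Three of the four torsion forms are conformally invariant, and the fourth records the gradient of the conformal factor. This leads to a closed differential inequality for a single function that dominates the torsion and the whole curvature tensor (Theorem~\ref{inequalitythm}).

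These results do not solve the existence problem for holonomy \G, since we give no topological condition that bounds the diameter. Singularities are not removed as they would be by surgery: the corresponding degeneration is postponed to infinite time. Also, the flow is fully nonlinear and has a preferred length scale.

Section~\ref{reviewsec} collects the formulas we need. Section~\ref{flowsec} defines the flow and proves long-time existence. Section~\ref{closedsec} treats conformally closed structures, and Section~\ref{convergencesec} treats convergence. The higher derivative estimates are in the appendix.

\subsection{Notation and Conventions}

Throughout, $M$ is a compact connected $7$-manifold. We use the sign and orientation conventions of~\cite{K}. A \G-structure $\ph$ has metric $g$, dual $4$-form $\psi$, curvature tensor $\Rm$ and Weyl tensor $W$. Indices refer to an orthonormal frame, $R_{jk} = R_{ljkl}$, and $\Delta = \nabla_i \nabla_i$. Norms are tensor norms.

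For a $2$-tensor $A$ and a covariant tensor $B$ we put
\[ (A \diamond B)_{i_1 \cdots i_k} = A_{i_1 p} B_{p i_2 \cdots i_k} + \cdots + A_{i_k p} B_{i_1 \cdots i_{k-1} p}, \]
so that $g \diamond \ph = 3\ph$. We identify vector fields with $1$-forms, and write $(\Div A)_q = \nabla_p A_{pq}$ and $(\curl Y)_q = \nabla_a Y_b \, \ph_{abq}$.

The symbol $A * B$ denotes a universal bilinear expression formed using $g$, $\ph$ and $\psi$. Similarly $\ph * A$ is a universal linear expression in $A$, and $T^k = T * \cdots * T$.

\section{Torsion, curvature and conformal change} \label{reviewsec}

\subsection{Review of the torsion tensor}

The formulas in this subsection are from~\cite[Sections 2--4]{K}. The torsion $T$ and the torsion forms are defined by $\nabla_l \ph_{abc} = T_{ln} \psi_{nabc}$ and
\begin{equation} \label{torsionformseq}
d\ph = \tau_0 \psi + 3\theta \wedge \ph + {*\tau_3}, \qquad d\psi = 4\theta \wedge \psi + {*\tau_2}.
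\end{equation}
We write $\theta$ for the form called $\tau_1$ in~\cite{K}. Then $T = T_1 + T_{27} + T_7 + T_{14}$, where $T_1$ and $T_{27}$ correspond to $\tau_0$ and $\tau_3$, while $T_7 = \theta \hk \ph$ and $T_{14} = -\frac12 \tau_2$. We set
\[ \To = T - T_7, \qquad \tau = 2T_{14}. \]
If $\ph$ is closed then $\tau = d^*\ph$.

Under a flow $\dt \ph = h \diamond \ph + X \hk \psi$ with $h$ symmetric, we have $\dt g = 2h$ and
\begin{equation} \label{variationeq}
\dt T_{pq} = T_{pl} h_{lq} + T_{pl} X_k \ph_{klq} + \nabla_a h_{bp} \, \ph_{abq} + \nabla_p X_q .
\end{equation}
The Lie derivative of $\ph$ is
\begin{equation} \label{lieeq}
\mathcal L_Y \ph = \tfrac12 (\mathcal L_Y g) \diamond \ph + \left( Y \hk T - \tfrac12 \curl Y \right) \hk \psi .
\end{equation}
The \G-Bianchi identity is
\begin{equation} \label{bianchieq}
\nabla_m T_{pq} - \nabla_p T_{mq} = \left( T_{ma} T_{pb} + \tfrac12 R_{mpab} \right) \ph_{abq}.
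\end{equation}
It shows that the $\Omega^2_7$ part of $\Rm$, and hence $\Ric$, has the form $\ph * \nabla T + T^2$. The scalar curvature is
\begin{equation} \label{scalareq}
R = -12 \Div \theta + 30|\theta|^2 + 6|T_1|^2 - |T_{27}|^2 - |T_{14}|^2 .
\end{equation}

We collect the second order invariants in the triple
\[ S = (W, \, \nabla \To, \, \nabla \theta). \]
Modulo $T^2$, the triple $S$ and the pair $(\Rm, \nabla T)$ are linear functions of each other.

\subsection{Conformal change}

If $\ph$ is replaced by $e^{3u}\ph$, then $g$, $\To$, $W$ and $\theta$ become $e^{2u}g$, $e^u \To$, $e^{2u}W$ and $\theta + du$. We call $\ph$ \emph{conformally closed} if $\ph = e^{3u}\ph_c$ with $d\ph_c = 0$. In that case $\theta = du$.

Let $\gamma = \tau_0 \psi + {*\tau_3}$. Differentiating~\eqref{torsionformseq} gives
\begin{equation} \label{dthetaeq}
3 \, d\theta \wedge \ph = 3\theta \wedge \gamma - d\gamma .
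\end{equation}
Wedge product with $\ph$ is injective on $2$-forms, so $d\theta = \ph * \nabla \To + T * \To$.

\begin{lemma} \label{vanishinglemma}
Suppose that a universal polynomial in $T$ and $\nabla T$ vanishes for all conformal rescalings of the flat \G-structure on $\mathbb R^7$. Then it can be written so that every term has a factor $\To$ or $\nabla \To$.
\end{lemma}
\begin{proof}
By~\eqref{dthetaeq} it is a polynomial in $\To$, $\nabla \To$, $\theta$ and the symmetric part of $\nabla \theta$. For the structures in the statement, the first two vanish, and the last two take arbitrary values at a given point.
\end{proof}

\section{The flow and its long-time existence} \label{flowsec}

\subsection{Definition of the flow}

The flow involves a small absolute constant $\eps \in (0, \frac12]$, fixed in Appendix~\ref{appendixsec}, and a large absolute constant $b \geq 1$, fixed in Theorem~\ref{inequalitythm}. Put $\Lambda = b^2/\eps$. Fix a smooth function $f$ with $0 \leq f' \leq 1$ such that $f(s) = 0$ for $s \leq 2$, $f(s) > 0$ for $s > 2$, and $f(s) = s - 3$ for $s \geq 4$.

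\begin{defn} \label{flowdefn}
For a \G-structure $\ph$ let
\begin{align*}
\Phi &= \Lambda^2 |T|^2 + \left( 1 + b^2|W|^2 + b^2|\nabla \To|^2 + \eps^2 |\nabla \theta|^2 \right)^{1/2}, \qquad \sigma = f(\Phi), \\
q &= 2\, T_{14} T_{14}^t - 5\, \theta \otimes \theta + \left( 6|\theta|^2 + |T_1|^2 - \tfrac13 |T_{14}|^2 \right) g .
\end{align*}
The flow studied in this paper is
\begin{equation} \label{floweq}
\boxed{\; \dt \ph = (-\Ric + q + \sigma g) \diamond \ph + (\Div T - \theta \hk T_{14}) \hk \psi - 2\, \theta \wedge \tau - 5\, \mathcal L_\theta \ph \;}
\end{equation}
\end{defn}

Note that $|T|^2 + |\nabla T| + |\Rm| \leq C\Phi$. Pulling back by the diffeomorphisms generated by $5\theta$ removes the last term of~\eqref{floweq}, and this step is reversible. The resulting equation, which we call the \emph{Ricci gauge}, has the form
\begin{equation} \label{riccigaugeeq}
\dt \ph = -\Ric \diamond \ph + (\Div T) \hk \psi + T^2 + 3\sigma \ph .
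\end{equation}

\begin{prop} \label{shorttimeprop}
The flow~\eqref{floweq} is parabolic modulo diffeomorphisms. It has a unique smooth solution for a short time, for any initial \G-structure.
\end{prop}
\begin{proof}
Fix a metric $\bar g$, let $Y^k = g^{ij}(\Gamma^k_{ij} - \bar\Gamma^k_{ij})$, and add $\mathcal L_Y \ph$ to~\eqref{riccigaugeeq}. Consider a variation $h \diamond \ph + X \hk \psi$ and keep only the terms of highest order. Then $Y$ varies by $Y' = 2 \Div h - d \tr h$, and $-\Ric$ varies by $\Delta h - \frac12 \mathcal L_{Y'} g$. By~\eqref{variationeq}, $\Div T$ varies by $\Delta X + \frac12 \curl Y'$. So by~\eqref{lieeq} the modified equation is
\begin{equation} \label{deturckeq}
\dt \ph = g^{ij} \bar\nabla_i \bar\nabla_j \ph + F(\ph, \bar\nabla \ph) + 3\sigma \ph
\end{equation}
for a smooth function $F$.

The last term contributes to the symbol only in the direction of $\ph$. The symbol is therefore triangular with respect to $\Lambda^3 = \mathbb R \ph \oplus \ph^\perp$, and it equals $|\xi|^2$ on the quotient $\ph^\perp$. Under a variation $3u\ph$, the only part of $\Phi$ that involves second derivatives of $u$ is $\nabla \theta$. Hence the remaining eigenvalue is at least $(1 - \eps)|\xi|^2$.

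Thus~\eqref{deturckeq} is a parabolic system, and it is well posed for a short time~\cite[Chapter 8]{Lu}. Existence and uniqueness for~\eqref{riccigaugeeq} follow by the harmonic map heat flow argument of~\cite[Section 6]{H2}.
\end{proof}

\begin{prop} \label{volumeprop}
The total volume $V$ of a solution satisfies
\begin{equation} \label{volumeeq}
\frac{dV}{dt} \geq \int_M \left( \tfrac23 |T|^2 + 7\sigma \right) \vol .
\end{equation}
The fixed points of~\eqref{floweq} are exactly the torsion-free \G-structures with $b|\Rm| \leq \sqrt3$. Every torsion-free \G-structure has a constant multiple that is a fixed point.
\end{prop}
\begin{proof}
The form $\theta \wedge \tau$ is orthogonal to $\ph$, because $\tau \wedge \psi = 0$. Hence~\eqref{scalareq} gives
\begin{align*}
\dt \log \vol &= -R + \tr q + 7\sigma - 5 \Div \theta \\
&= 7 \left( \Div \theta + |\theta|^2 + \sigma \right) + |T_1|^2 + |T_{27}|^2 + \tfrac23 |T_{14}|^2 .
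\end{align*}
Since $|T_7|^2 = 6|\theta|^2$, this proves~\eqref{volumeeq}. The other statements follow.
\end{proof}

\subsection{Evolution of the torsion and curvature}

Any flow can be written uniquely as $\dt \ph = A \diamond \ph$, where $A$ has no $\Omega^2_{14}$ part. We set
\[ D_t B = \dt B - A \diamond B, \qquad \Box = D_t - \Delta . \]
The operator $D_t$ annihilates $\ph$, $g$ and $\psi$, so it commutes with all contractions and projections.

\begin{lemma} \label{evolutionlemma}
Let $(\mathcal R Z)_{pq} = 2R_{mpqn} Z_{mn}$. Under~\eqref{riccigaugeeq} or~\eqref{floweq},
\begin{align}
\Box T &= \mathcal R T + T * \nabla T + T^3 - \sigma T + d\sigma \hk \ph, \label{Teq} \\
\Box S &= T * \nabla S + (S + T^2) * (S + T^2) - 2\sigma S + T * d\sigma + (0, 0, \nabla^2 \sigma). \label{Seq}
\end{align}
\end{lemma}
\begin{proof}
The time derivatives are linear in $\dt \ph$, so we can treat its terms separately.

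First omit $3\sigma\ph$ from~\eqref{riccigaugeeq}, and compute modulo $T * \nabla T + T^3$. By~\eqref{variationeq},
\[ D_t T_{pq} \equiv -\nabla_a R_{bp} \, \ph_{abq} + \nabla_p \nabla_m T_{mq}. \]
Applying $\nabla_m$ to~\eqref{bianchieq} gives
\[ \Delta T_{pq} \equiv \nabla_m \nabla_p T_{mq} + \tfrac12 \nabla_m R_{mpab} \, \ph_{abq} + \tfrac12 R_{mpab} T_{mn} \psi_{abnq}. \]
By the Ricci identity the first term is $\nabla_p \nabla_m T_{mq} - R_{mpqn}T_{mn}$. By the second Bianchi identity the second is $-\nabla_a R_{bp} \, \ph_{abq}$. The third is $-R_{mpqn}T_{mn}$, because contraction with $\psi$ acts as $2$ on $\Omega^2_{14}$ and the $\Omega^2_7$ part of $\Rm$ can be discarded. So $\Box T \equiv \mathcal R T$.

Differentiating this equation gives an equation of the form~\eqref{Seq}, with $\sigma = 0$, for $\nabla T$. Since $\dt g = -2\Ric + T^2$, the curvature satisfies an equation of the same form. Hence so does $S$.

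The term $-5\mathcal L_\theta \ph$ adds $\theta * \nabla B + \nabla \theta * B$ to the evolution of any natural tensor $B$. Such terms are already present in~\eqref{Teq} and~\eqref{Seq}.

Finally, for $\dt \ph = 3\sigma\ph$ the rules for conformal change give
\begin{gather*}
D_t \To = -\sigma \To, \qquad D_t \theta = d\sigma - \sigma\theta, \qquad D_t W = -2\sigma W, \\
D_t \nabla \To = -2\sigma \nabla \To + \To * d\sigma, \qquad D_t \nabla \theta = \nabla^2 \sigma - 2\sigma \nabla \theta + \theta * d\sigma .
\end{gather*}
These are the remaining terms.
\end{proof}

\subsection{The a priori estimate}

The following inequality is the central step.

\begin{thm} \label{inequalitythm}
If $b$ is large enough, then wherever $\Phi \geq 12$ a solution of~\eqref{floweq} satisfies
\begin{equation} \label{maineq}
\boxed{\; \dt \Phi \leq a_{ij} \nabla_i \nabla_j \Phi + C \Phi^{1/2} |d\Phi| - \Phi^2 \;}
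\end{equation}
Here $C$ is an absolute constant and $a$ is a symmetric tensor with $\frac12 g \leq a \leq \frac32 g$.
\end{thm}
\begin{proof}
In this proof $c$ denotes constants independent of $b$ and $\eps$. Put
\[ U = (bW, \, b\nabla \To, \, \eps \nabla \theta), \quad H = (1 + |U|^2)^{1/2}, \quad y = \Lambda |T|, \quad z = \Lambda |\nabla T|, \]
so that $\Phi = y^2 + H$. Every component of $S$ other than $W$ is controlled by $T$ and $\nabla T$. Hence
\[ |S| + |T|^2 \leq c\mu, \qquad \text{where} \quad \mu = \frac{H}{b} + \frac{z}{\Lambda} + \frac{y^2}{\Lambda^2}. \]
Since $|d\sigma| \leq |d\Phi|$, equation~\eqref{Teq} gives
\begin{equation} \label{yeq}
\Box y^2 \leq -2z^2 - 2\sigma y^2 + c\, y^2 \mu + c\Lambda y |d\Phi| .
\end{equation}

Next, $\Box H = (\langle U, \Box U \rangle - G)/H$, where $G = |\nabla U|^2 - |dH|^2 \geq 0$. We have
\[ b\,|T||\nabla S| \leq \frac{b}{\eps} |T| |\nabla U| = \frac{y}{b} |\nabla U|, \qquad \frac{|U|^2}{H} \geq H - 1 . \]
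Therefore~\eqref{Seq} gives
\begin{equation} \label{Heq}
\Box H \leq -\frac{G}{H} - 2\sigma(H - 1) + \frac{\eps^2}{H} \langle \nabla \theta, \nabla^2 \sigma \rangle + \frac{c}{b}\, y |\nabla U| + c\, b \mu^2 + c\, y |d\Phi| .
\end{equation}

From $H = \Phi - y^2$ we get $|\nabla U| \leq G^{1/2} + 2yz + |d\Phi|$. Since $y^2 \leq \Phi$, $H \leq \Phi$ and $\Lambda \geq b^2$, the three error terms satisfy
\begin{align*}
\frac{c}{b}\, y|\nabla U| &\leq \frac{G}{H} + \frac{z^2}{2} + \frac{c}{b^2} \Phi^2 + c\, y|d\Phi|, \\
c\, y^2 \mu &\leq \frac{z^2}{2} + \frac{c}{b} \Phi^2, \\
c\, b\mu^2 &\leq \frac{c}{b^3} z^2 + \frac{c}{b} \Phi^2 .
\end{align*}
Adding~\eqref{yeq} and~\eqref{Heq}, and taking $b$ large, we obtain
\[ \Box \Phi \leq \frac{\eps^2}{H} \langle \nabla \theta, \nabla^2 \sigma \rangle + c\Lambda \Phi^{1/2} |d\Phi| - 2\sigma(\Phi - 1) + \tfrac14 \Phi^2 . \]

Where $\Phi \geq 12$ we have $\sigma = \Phi - 3$. So $\nabla^2 \sigma = \nabla^2 \Phi$ and $2\sigma(\Phi - 1) \geq \frac{11}{8} \Phi^2$. Let $a$ be the symmetric part of $g + \eps^2 H^{-1} \nabla \theta$. Then $|a - g| \leq \eps \leq \frac12$, and~\eqref{maineq} follows.
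\end{proof}

\begin{thm} \label{longtimethm}
For every \G-structure $\ph_0$ on a compact $7$-manifold, the solution of~\eqref{floweq} starting at $\ph_0$ exists for all $t \geq 0$, and
\begin{equation} \label{universaleq}
\boxed{\; \Phi \leq \max(12, \, 1/t) \;}
\end{equation}
For $t \geq 1$ and every $k \geq 0$ we have $|\nabla^k T| + |\nabla^k \Rm| \leq C_k$, where $C_k$ depends only on $k$.
\end{thm}
\begin{proof}
By~\eqref{maineq}, the function $m(t) = \max_M \Phi$ satisfies $m' \leq -m^2$ whenever $m \geq 12$, in the sense of Dini derivatives. This gives~\eqref{universaleq}, and also $m(t) \leq \max(12, m(0))$.

Suppose the maximal time of existence is finite. Proposition~\ref{derivativeprop} bounds all covariant derivatives of $T$ and $\Rm$ up to that time, and hence all covariant derivatives of $\dt \ph$. As in~\cite[Section 14]{H1}, $\ph(t)$ then converges smoothly to a \G-structure. Proposition~\ref{shorttimeprop} extends the solution, which is a contradiction. The last statement is Proposition~\ref{derivativeprop} with $K = 12$.
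\end{proof}

One can always keep curvature bounded by the nonlocal device of rescaling the whole manifold by the maximum of the curvature. This freezes the evolution everywhere as soon as one point becomes singular. Our flow behaves differently. The next theorem shows that the rate of expansion $\sigma$ at a point is bounded in terms of the initial data near that point, however bad the data are elsewhere.

\begin{thm} \label{localthm}
There is an absolute constant $C$ with the following property. If $\Phi \leq r^{-2}$ at time $0$ on the ball $B_{g(0)}(x_0, r)$, then $\Phi(x_0, t) \leq Cr^{-2}$ for all $t \geq 0$.
\end{thm}
\begin{proof}
We first claim that there is an absolute constant $L \geq 1$ as follows. Let $K \geq 48$, $s \leq 1/K$ and $B = B_{g(0)}(x, LK^{-1/2})$. If $\Phi \leq 2K$ on $B \times [0,s]$ and $\Phi \leq K/4$ on $B \times \{0\}$, then $\Phi(x,s) \leq K/4$.

Indeed, on $B \times [0,s]$ we have $|\Rm| + |\dt g| \leq C_0 K$ for an absolute constant $C_0$. Let
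\[ \eta = 2K^2 L^{-2} e^{C_0 K t} \, d_{g(t)}(x, \cdot)^2 . \]
The set $\{\eta < 2K\}$ lies in $B \times [0,s]$. On this set, in the sense of upper barriers and using Hessian comparison,
\[ \dt \eta \geq 0, \qquad |d\eta| \leq CK^{3/2}/L, \qquad \nabla^2 \eta \leq (CK^2/L)\, g . \]
We have $\Phi - \eta \leq K/4$ on its parabolic boundary. At a larger maximum of $\Phi - \eta$, inequality~\eqref{maineq} would give $0 \leq CK^2/L - K^2/16$. This is false for large $L$, so the claim holds.

Now suppose $K_0 = \Phi(x_0, t_0) > (48 + 16L^2) r^{-2}$. Since $\Phi \geq 1$ we have $r \leq 1$, so $K_0 > 48$, and $t_0 \leq 1/K_0$ by~\eqref{universaleq}. The claim gives a point $(x_1, t_1)$ with
\[ t_1 \leq t_0, \qquad d_{g(0)}(x_0, x_1) \leq LK_0^{-1/2}, \qquad K_1 = \Phi(x_1, t_1) > 2K_0 . \]
We can repeat this indefinitely, because $\sum_i LK_i^{-1/2} < 4LK_0^{-1/2} < r$. Then $\Phi$ is unbounded on $M \times [0, t_0]$, which is impossible.
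\end{proof}

\begin{rmk}
The proofs of Theorems~\ref{inequalitythm}, \ref{longtimethm} and~\ref{localthm} use only the shape~\eqref{riccigaugeeq} of the equation. They apply with any quadratic torsion terms, after adjusting $b$. For example, adding $3\sigma\ph$ to the Ricci-harmonic flow of~\cite{D} makes it exist for all time. Our particular terms are chosen for Proposition~\ref{volumeprop} and Section~\ref{closedsec}.
\end{rmk}

\begin{rmk} \label{riemannianrmk}
No term $2\sigma(\Rm)g$ with $\sigma(0) = 0$ does the same for the Ricci flow. Let $s(\kappa)$ be the value of $\sigma$ on the $7$-sphere of curvature $\kappa$. To stop small spheres from shrinking one needs $s(\kappa) \geq 6\kappa$ for large $\kappa$. But modulo diffeomorphisms, conformal variations of the sphere have diffusion coefficient $1 - \frac27 s'(\kappa)$, so parabolicity requires $s' < \frac72$. In the \G\ setting, the Ricci curvature is absorbed instead by the term $-2z^2$ in~\eqref{yeq}.
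\end{rmk}

\section{Conformally closed \G-structures} \label{closedsec}

In this section a subscript $c$ marks the objects associated to a closed \G-structure $\ph_c$. By~\cite{Br, LW1}, the velocity of the Laplacian flow is
\begin{equation} \label{laplacianeq}
d\tau_c = h_c \diamond \ph_c, \qquad h_c = -\Ric_c + 2\, T_c T_c^t - \tfrac13 |T_c|^2 g_c .
\end{equation}

\begin{lemma} \label{closedlemma}
On an open set where $\ph = e^{3u}\ph_c$ with $d\ph_c = 0$, the right hand side of~\eqref{floweq} equals
\[ e^{3u} \, d(e^{-2u}\tau_c) + 3\left( \Div \theta + |\theta|^2 + \sigma \right) \ph . \]
\end{lemma}
\begin{proof}
Here $\theta = du$, $T = T_{14} + \theta \hk \ph$ and $T_{14} = e^u T_c$. Since $T_c$ is coclosed for $g_c$, we have $\Div T_{14} = 4\, \theta \hk T_{14}$. Also
\[ \Div(\theta \hk \ph)_q = \theta_k T_{pn} \psi_{pnkq} = 2(\theta \hk T_{14})_q . \]
So $\Div T = 6\, \theta \hk T_{14}$. By~\eqref{lieeq}, the right hand side of~\eqref{floweq} reduces to
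\[ (-\Ric - 5\nabla \theta + q + \sigma g) \diamond \ph - 2\, \theta \wedge \tau . \]
The conformal change formula for the Ricci tensor is
\[ \Ric_c = \Ric + 5\nabla \theta + 5\, \theta \otimes \theta + (\Div \theta - 5|\theta|^2) g . \]
Hence $-\Ric - 5\nabla \theta + q = h_c + (\Div \theta + |\theta|^2) g$. By~\eqref{laplacianeq} we have $h_c \diamond \ph = e^u d\tau_c$. Since $\tau = e^u \tau_c$, the result follows.
\end{proof}

\begin{thm} \label{closedthm}
Suppose that $\ph(0) = e^{3u(0)}\ph_c(0)$ is conformally closed. Then $\ph(t) = e^{3u(t)}\ph_c(t)$ for all $t \geq 0$, where $\ph_c(t)$ is closed and
\begin{equation} \label{weightedeq}
\boxed{\; \dt \ph_c = d\left( e^{-2u}\tau_c \right), \qquad \dt u = \Delta_g u + |du|_g^2 + \sigma \;}
\end{equation}
The class $[\ph_c] \in H^3(M, \mathbb R)$ is constant. Hitchin's functional $\int_M \vol_c$ has positive time derivative unless $\ph_c$ is torsion-free.
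\end{thm}
\begin{proof}
Let $N = T_1 + T_{27}$ be the symmetric part of $T$. By~\eqref{torsionformseq} and~\eqref{dthetaeq}, $N$ vanishes identically if and only if $\ph$ is locally conformally closed. By~\eqref{Teq},
\[ \Box N = -\sigma N + \mathcal P, \]
where $\mathcal P$ is a smooth function of the $2$-jet of $\ph$. By Lemma~\ref{closedlemma}, the velocity at a conformally closed structure is tangent to the conformally closed structures. So $\mathcal P$ vanishes on the $2$-jet of any such structure.

We claim that $|\mathcal P| \leq C\nu$ on any compact time interval, where $\nu = |N| + |\nabla N|$. It suffices to prove this at points where $\nu$ is small. Work in coordinates centred at such a point. By~\eqref{dthetaeq} we have $|d\theta| \leq C\nu$ there, so there is a quadratic polynomial $v$ such that the $1$-jet of $\theta - dv$ is $O(\nu)$. Then the $1$-jet of
\[ d(e^{-3v}\ph) = e^{-3v}\left( 3(\theta - dv) \wedge \ph + \gamma \right) \]
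is $O(\nu)$. By the Poincar\'e lemma for polynomial forms, the quadratic Taylor polynomial of $e^{-3v}\ph$ can be made closed by a change of size $O(\nu)$. So the $2$-jet of $\ph$ is within $O(\nu)$ of one on which $\mathcal P$ vanishes. This proves the claim.

It follows that $\Box |N|^2 \leq C|N|^2$, and so $N \equiv 0$.

Define $u(t)$ by integrating $\dt u = \Div \theta + |\theta|^2 + \sigma$. On a ball, write $\ph = e^{3v}\ph'$, where $dv = \theta$, the form $\ph'$ is closed, and $v$ is smooth in $t$. Lemma~\ref{closedlemma} gives
\[ \dt \ph' + 3\, \dt(v - u)\, \ph' = d(e^{-2v}\tau') . \]
Applying $d$ shows that $\theta - du$ is independent of $t$, and hence zero. We may therefore take $v = u$, which proves~\eqref{weightedeq}.

Finally, by the first variation formula of~\cite{Hi},
\[ \frac{d}{dt} \int_M \vol_c = \frac13 \int_M d(e^{-2u}\tau_c) \wedge \psi_c = \frac13 \int_M e^{-2u} \, \tau_c \wedge {*_c \tau_c} . \qedhere \]
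\end{proof}

\begin{rmk}
By Lemma~\ref{closedlemma}, a Laplacian flow solves~\eqref{floweq} for as long as $\Phi \leq 2$. Every Laplacian flow on a compact time interval satisfies this bound after a parabolic rescaling. Thus~\eqref{weightedeq} can be made to agree with the Laplacian flow up to any chosen time before its first singularity. It then continues for all time through closed \G-structures in the same class. For a different coupling of \G-structures to a conformal factor, see~\cite{KPS}.
\end{rmk}

\section{Convergence to torsion-free \G-structures} \label{convergencesec}

\subsection{Decay of the torsion}

Write~\eqref{floweq} as
\begin{equation} \label{spliteq}
\dt \ph = P + 3\left( \Div \theta + |\theta|^2 + \sigma \right) \ph ,
\end{equation}
and let $L_\ph = -\Delta - \mathcal R$, acting on $2$-tensors. When $\ph$ is torsion-free, $L_\ph$ is the Lichnerowicz Laplacian. It then commutes with parallel bundle maps, and so acts as the Hodge Laplacian on the four forms that make up a $2$-tensor.

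\begin{lemma} \label{structurelemma}
We have $P = \ph * \nabla \To + T * \To$, and
\begin{equation} \label{Toeq}
D_t \To = -L_\ph \To - \sigma \To + T * \nabla \To + (\nabla T + T^2) * \To .
\end{equation}
\end{lemma}
\begin{proof}
By definition $P = \ph * \nabla T + T^2$.

By the first Bianchi identity, the action of $\mathcal R$ on $\Omega^2_7$ involves only the $\Omega^2_7$ part of $\Rm$. Also $\mathcal R$ is self-adjoint. So projecting~\eqref{Teq} gives
\[ D_t \To + L_\ph \To + \sigma \To = T * \nabla T + T^3 . \]
By Lemma~\ref{closedlemma}, this expression and $P$ both vanish for conformal rescalings of the flat structure. Now apply Lemma~\ref{vanishinglemma}.
\end{proof}

\begin{lemma} \label{gaplemma}
Let $\ph_\infty$ be torsion-free. There is $c > 0$ such that, for all $\ph$ in a $C^\infty$ neighbourhood of $\ph_\infty$, both $Z = T$ and $Z = \To$ satisfy
\[ \int_M \langle L_\ph Z, Z \rangle \, \vol \geq c\, \|Z\|_{H^1}^2 . \]
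\end{lemma}
\begin{proof}
Otherwise there are $\ph_j \to \ph_\infty$ such that $n_j = \|Z_j\|_{H^1} > 0$ and
\[ \limsup_j \; n_j^{-2} \int_M \langle L_{\ph_j} Z_j, Z_j \rangle \, \vol_j \leq 0 . \]
A subsequence of $Z_j/n_j$ converges weakly in $H^1$ and strongly in $L^2$. The limit is nonzero, since otherwise the displayed ratio would tend to $1$. As $L_{\ph_\infty} \geq 0$, the limit lies in its kernel. So it corresponds to harmonic forms $z_0, z_1, z_2, z_3$, not all zero. If $Z = \To$ then $z_1 = 0$.

If $Z = T$, let $\ph_j' = \ph_j$. If $Z = \To$, let $\ph_j' = e^{-3v_j}\ph_j$, where $v_j \to 0$ is chosen so that $\theta_j' = \theta_j - dv_j$ is coclosed for $g_\infty$. We claim that $\|\theta_j'\|_{L^2} \leq Cn_j$.

This is clear in the first case. In the second, \eqref{dthetaeq} gives $\|d\theta_j'\|_{L^2} \leq Cn_j$. If the claim failed, a subsequence of $\theta_j'/\|\theta_j'\|_{L^2}$ would converge in $L^2$ to a harmonic form $\vartheta \neq 0$. The exact forms $d\psi_j'/\|\theta_j'\|_{L^2}$ would then converge to the nonzero harmonic form $4\vartheta \wedge \psi_\infty$, which is impossible.

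So we may assume that $\theta_j'/n_j$ converges weakly in $L^2$ to some $\vartheta$. If $Z = T$ then $\vartheta = z_1$. The exact forms $d\ph_j'/n_j$ and $d\psi_j'/n_j$ converge weakly to
\[ z_0 \psi_\infty + 3\vartheta \wedge \ph_\infty + {*z_3} \qquad \text{and} \qquad 4\vartheta \wedge \psi_\infty + {*z_2} . \]
These limits are orthogonal to all harmonic forms. Pairing them with $z_0\psi_\infty$, $*z_3$, $z_1 \wedge \psi_\infty$ and $*z_2$ shows that every $z_i$ vanishes, a contradiction.
\end{proof}

\begin{cor} \label{decaycor}
Let $\ph_\infty$ be a fixed point of~\eqref{floweq}. There is $c > 0$ such that, while a solution lies in a small $C^\infty$ neighbourhood of $\ph_\infty$,
\begin{equation} \label{decayeq}
\frac{d}{dt} \|\To\|_{L^2}^2 \leq -c\, \|\To\|_{L^2}^2 .
\end{equation}
If $\Phi(\ph_\infty) < 2$ everywhere, then every solution that starts close enough to $\ph_\infty$ converges exponentially fast to a torsion-free \G-structure.
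\end{cor}
\begin{proof}
Near $\ph_\infty$ the quantities $T$, $\nabla T$, $\sigma$ and $\dt \log \vol$ are uniformly small. So~\eqref{decayeq} follows from~\eqref{Toeq} and Lemma~\ref{gaplemma}.

If $\Phi(\ph_\infty) < 2$, then $\sigma \equiv 0$ near $\ph_\infty$. Equation~\eqref{Teq} then gives~\eqref{decayeq} with $T$ in place of $\To$. A solution that starts close to $\ph_\infty$ stays close for $t \leq 1$. For $t \geq 1$, interpolate between the $L^2$ decay and the bounds of Theorem~\ref{longtimethm}. While the solution stays in the neighbourhood, every $C^k$ norm of $T$ is small and decays exponentially. The same is true of $\dt \ph = \ph * \nabla T + T^2$. Hence the solution never leaves the neighbourhood, and it converges.
\end{proof}

\subsection{Behaviour at infinite time}

\begin{thm} \label{convergencethm}
Let $\ph(t)$ be the solution of~\eqref{floweq} starting from any \G-structure on $M$. Exactly one of the following occurs as $t \to \infty$.
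\begin{enumerate}
\item[(i)] $\ph(t)$ converges in $C^\infty$ to a torsion-free \G-structure on $M$.
\item[(ii)] The volume tends to infinity.
\item[(iii)] The volume is bounded, and the volumes of all unit balls tend to zero uniformly.
\end{enumerate}
In cases (ii) and (iii) the diameter tends to infinity. If $\ph(0)$ is conformally closed and (i) holds, then $\ph_c(t)$ converges to a torsion-free \G-structure in the class $[\ph_c(0)]$.
\end{thm}
\begin{proof}
The curvature is bounded for $t \geq 1$, and $V(t) \geq V(0)$. So by volume comparison, a diameter bound along any sequence $t_j \to \infty$ excludes (ii) and (iii). We assume that neither (ii) nor (iii) holds, and prove (i).

\emph{Step 1: a subsequence has bounded diameter.} The volume is nondecreasing and bounded. By~\eqref{volumeeq}, the function $I(t) = \int_M (|T|^2 + \sigma)\, \vol$ is integrable. Its derivative is bounded for $t \geq 1$ by Theorem~\ref{longtimethm}. Hence $I(t) \to 0$.

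Choose $t_j \to \infty$ and points $x_j$ whose unit balls have volume bounded below. A subsequence of $(M, \ph(t_j), x_j)$ has a complete Cheeger--Gromov limit. This limit is torsion-free, hence Ricci-flat, and it has finite volume. By the theorem of Calabi and Yau~\cite{Y}, a complete noncompact manifold with $\Ric \geq 0$ has infinite volume. So the limit is compact, and the diameters at the times $t_j$ are at most some constant $D$.

\emph{Step 2: decay while the diameter is bounded.} Let $\mathcal C$ be the set of times $t \geq 1$ at which the diameter is at most $2D$. The structures $\ph(t)$ with $t \in \mathcal C$ are precompact modulo diffeomorphisms. Since $I(t) \to 0$, all their limits as $t \to \infty$ are fixed points. Hence $T \to 0$ in every $C^k$ along $\mathcal C$, and~\eqref{decayeq} holds with a single constant $c$ for all large $t \in \mathcal C$.

Let $J_j$ be the largest interval in $\mathcal C$ that starts at $t_j$. Interpolation and Lemma~\ref{structurelemma} give
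\begin{equation} \label{Pdecayeq}
|\nabla^k P| \leq \eta_{j,k} \, e^{-c(t - t_j)/4} \qquad \text{for } t \in J_j,
\end{equation}
where $\eta_{j,k} \to 0$ as $j \to \infty$ for each $k$.

\emph{Step 3: the diameter stays bounded.} Below, $o(1)$ tends to zero as $j \to \infty$, uniformly on $M \times J_j$. Write $\ph = e^{3w}\hat\ph$, where
\[ w(t_j) = 0, \qquad \dt w = \Div \theta + |\theta|^2 + \sigma . \]
By~\eqref{spliteq} we have $\dt \hat\ph = e^{-3w}P$. So by~\eqref{Pdecayeq}, $\hat\ph(t)$ differs from $\ph(t_j)$ by $o(1)$, measured with $g(t_j)$. Moreover
\[ \dt(\theta - dw) = \ph * \nabla P + T * P, \]
and $\theta = o(1)$. Hence $|dw| = o(1)$ for as long as $|w| \leq 1$, and the oscillation of $w$ is then $o(1)$. Since $V(t)/V(t_j) = 1 + o(1)$, it follows that $w = o(1)$.

Thus $\ph(t)$ differs from $\ph(t_j)$ by $o(1)$ throughout $J_j$. For large $j$ the diameter therefore never reaches $2D$, and $J_j = [t_j, \infty)$. Letting $j \to \infty$ shows that $\ph(t)$ converges uniformly to a continuous \G-structure.

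\emph{Step 4: smooth convergence.} The connection
\[ \nabla^\theta_X Y = \nabla_X Y - \theta(X) Y - \theta(Y) X + g(X,Y)\, \theta \]
is conformally invariant. So its time derivative has the form $\ph * \nabla P + T * P$, and decays exponentially together with all its covariant derivatives. The tensor $\nabla - \nabla^\theta$ is bounded together with all its covariant derivatives.

Integrating in time and inducting on $k$, we find that $\nabla$ and $\ph$ are bounded in every $C^k$ with respect to a fixed connection. So the convergence is smooth, and the limit is torsion-free.

In the conformally closed case $u = u(t_j) + w$ converges, and $du = \theta \to 0$. Hence the limit of $\ph_c$ is a constant multiple of the limit of $\ph$.
\end{proof}

\begin{rmk}
Together with Corollary~\ref{decaycor}, this shows that $M$ has a torsion-free \G-structure if and only if some solution of~\eqref{floweq} has bounded diameter along a sequence of times tending to infinity. In that case a nonempty open set of initial data gives convergence. If $\pi_1(M)$ is finite, the limits have holonomy exactly \G~\cite{J}. On a manifold with no torsion-free \G-structure, such as $S^7$, every solution falls under (ii) or (iii). We do not know whether (iii) ever occurs.
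\end{rmk}

\appendix

\section{Higher derivative estimates} \label{appendixsec}

The estimates of~\cite{LW1, C} do not apply to~\eqref{floweq}, because $\sigma$ depends nonlinearly on second derivatives. We use $L^p$ theory instead. Fix $p = 10$. Since $p > 7 + 2$, functions in the parabolic Sobolev space $W^{2,1}_p$ have H\"older continuous spatial gradients~\cite{LSU}. Let $A \geq 1$ be a constant such that
\begin{equation} \label{CZeq}
\|\partial^2 w\|_{L^p} \leq A\, \|(\dt - \Delta) w\|_{L^p}
\end{equation}
for all smooth compactly supported $w$ on $\mathbb R^7 \times (-\infty, 0]$. The constant in Definition~\ref{flowdefn} is $\eps = 1/(4A)$.

\begin{prop} \label{derivativeprop}
For each $K$ there is $\rho > 0$ with the following property. Suppose that a solution of~\eqref{floweq} satisfies $\Phi \leq K$ on $M \times [0,s]$, where $0 < s \leq \rho$. Then $|\nabla^k T| + |\nabla^k \Rm| \leq C(k, K, s)$ at time $s$.
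\end{prop}
\begin{proof}
The statement is diffeomorphism invariant, so we may start from the Ricci gauge~\eqref{riccigaugeeq}. Let $\eta > 0$ be a small absolute constant.

\emph{Step 1: choice of gauge.} Running the Ricci flow from $g(0)$ for a short time gives a metric $\bar g$ with $|g(0) - \bar g| \leq \eta$, whose curvature has all its derivatives bounded in terms of $K$~\cite{Sh}. Solve the harmonic map heat flow from $(M, g(t))$ to $(M, \bar g)$, starting at the identity. While this map is a diffeomorphism, the push-forward of $\ph$ solves~\eqref{deturckeq}. We denote the push-forward by $\ph$ again. The tensor $\kappa = g - \bar g$ then satisfies
\begin{equation} \label{kappaeq}
\dt \kappa = g^{ij} \bar\nabla_i \bar\nabla_j \kappa + O(|\bar\nabla \kappa|^2) + B, \qquad |B| \leq C(K).
\end{equation}
The terms $T^2$ and $\sigma$ are bounded by hypothesis, and are included in $B$.

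While $|\kappa| \leq 3\eta$, it follows that $(\dt - g^{ij} \bar\nabla_i \bar\nabla_j)|\kappa|^2 \leq C(K)$. Hence $|\kappa| \leq 2\eta$ for a time $\rho(K)$. This keeps the differential of the map bounded above and below. So the map exists and remains a diffeomorphism on $[0,s]$.

We now pull back by the exponential maps of $\bar g$ to Euclidean balls of a fixed small radius. No bound on the injectivity radius is needed. All estimates below are interior estimates on backward parabolic cylinders, with constants depending on $K$ and $s$.

\emph{Step 2: $\ph$ is bounded in $W^{2,1}_p$.} For a cutoff function $\zeta$, integration by parts gives
\[ \|\zeta\, \partial \kappa\|_{L^{2p}}^2 \leq c\, \|\kappa\|_{L^\infty} \|\zeta^2 \partial^2 \kappa\|_{L^p} + C . \]
Apply~\eqref{CZeq} to $\zeta^2 \kappa$. If $\eta$ is small, both the quadratic term in~\eqref{kappaeq} and the deviation of $g^{ij}$ from the identity can be absorbed. So $g$ is bounded in $W^{2,1}_p$.

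Since $T$ and $\nabla T$ are bounded, $\partial \ph$ is bounded and $\partial^2 \ph$ is bounded in $L^p$. Equation~\eqref{deturckeq} then bounds $\dt \ph$ in $L^p$. In particular $\ph$ is uniformly H\"older continuous.

\emph{Step 3: $\partial \ph$ is bounded in $W^{2,1}_p$.} Let $v$ be a first spatial derivative of $\ph$. Differentiating~\eqref{deturckeq} gives
\begin{equation} \label{veq}
\dt v = g^{ij} \partial_i \partial_j v + 3\, \ell(\partial^2 v)\, \ph + E, \qquad |E| \leq C(1 + |\partial^2 \ph|),
\end{equation}
where $\ell$ is the derivative of $\sigma$ with respect to $\partial^2 \ph$.

On a small cylinder let $\ph_*$ be the value of $\ph$ at the centre, and choose linear coordinates that are orthonormal for $\ph_*$. Write $v = v^\perp + 3w\ph_*$ with $v^\perp \perp \ph_*$. As in Proposition~\ref{shorttimeprop}, a conformal variation affects $\sigma$ at highest order only through $\nabla \theta$. Hence
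\begin{align*}
|(\dt - \Delta) v^\perp| &\leq o(1)\, |\partial^2 v| + C|E|, \\
|(\dt - \Delta) w| &\leq \eps\, |\partial^2 w| + Cb\, |\partial^2 v^\perp| + o(1)\, |\partial^2 v| + C|E| .
\end{align*}
Here $\Delta$ is Euclidean, and $o(1)$ tends to zero uniformly with the size of the cylinder.

Multiply by a cutoff, and apply~\eqref{CZeq} first to $v^\perp$ and then to $w$. Since $A\eps = \frac14$, all second derivatives on the right are absorbed once the cylinder is small enough. So $v$ is bounded in $W^{2,1}_p$, and $\partial^2 \ph$ is uniformly H\"older continuous.

\emph{Step 4: higher derivatives.} Equation~\eqref{veq} is now a linear parabolic system with H\"older continuous coefficients and right hand side. Schauder estimates and induction bound all derivatives of $\ph$, and hence all covariant derivatives of $T$ and $\Rm$.
\end{proof}

\end{document}
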